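\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,enumerate}

\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\GG}{{\mathbf G}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\MM}{{\mathbf M}}
\newcommand{\UU}{{\mathbf U}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fsl}{{\mathfrak{sl}}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\abs}[1]{\vert #1\vert}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Aut}{\operatorname{Aut}}
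\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\mbr}{\medbreak}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{defin}[thm]{Definition}

\title[The orbit method in equal characteristic]{The orbit method in equal
characteristic and \\ Onn's conjecture for large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $\GG$ be a smooth affine group scheme over $\bZ$, and let $\fo$ be a compact
discrete valuation ring with uniformizer $\pi$ and residue characteristic $p$.
We prove that once $p$ exceeds a bound depending only on $\GG$, the complex group
algebra of $\GG(\fo/\pi^r)$ depends only on $r$ and the residue field, for all $r$
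simultaneously. The same holds for automorphism groups of finite $\fo$-modules
with $n$ generators, with a bound depending only on $n$. This proves Onn's
conjecture in each rank for all but finitely many primes. For such $p$, coadjoint
orbits give the character degrees of the first congruence subgroup of
$\GG(\bF_q[[t]])$, although there is no exponential map. For semisimple $\GG$, the
representation zeta function of $\GG(\bF_q[[t]])$ equals its $p$-adic counterpart
and is therefore virtually rational. We also show that the zeta function of
$SL_n(\bZ_p)$ converges for $\operatorname{Re}s>1$, for all $n$ and $p$. This is the
best possible bound that is independent of $n$.
\end{abstract}

\maketitle

\section*{Introduction}

The orbit method for compact $p$-adic groups was introduced by Howe \cite{howe}
and brought to its present form by Jaikin-Zapirain \cite{jz}. If $p$ is odd and
$P$ is a uniform pro-$p$-group with Lie algebra $\fp$, it matches the irreducible
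characters of $P$ with the orbits of $P$ on the Pontryagin dual $\fp^*$. An orbit
$\Om$ gives a character of degree $\abs{\Om}^{1/2}$. Boyarchenko and Sabitova
\cite{bs} traced this correspondence to a single fact: pullback along the
exponential map respects convolution of class functions. The method underlies much
of what is known about the \emph{representation zeta function}
$\zeta_G(s)=\sum_\chi\chi(1)^{-s}$ of a compact $p$-adic analytic group $G$. In
particular, it is proved in \cite{jz} that if $p$ is odd and the Lie algebra of $G$
is perfect, then $\zeta_G$ is \emph{virtually rational}. This means that it is a
finite sum $\sum_i n_i^{-s}f_i(p^{-s})$ with positive integers $n_i$ and rational
functions $f_i$.

\mbr

Over $\bF_q[[t]]$ these tools are missing. The congruence subgroups of
$SL_n(\bF_q[[t]])$ have no exponential map, and the nilpotence class of their finite
quotients eventually exceeds $p$. Moreover, for general groups of the form $1+J$,
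with $J$ a nilpotent $\bF_q$-algebra, coadjoint orbits are known to give the wrong
degrees \cite{gjj}. Nevertheless, Onn conjectured \cite{onn} that the complex group
algebra of $GL_n(\fo/\pi^r)$, and more generally of the automorphism group of
$\bigoplus_{i=1}^n\fo/\pi^{\la_i}$, depends on the compact discrete valuation ring
$\fo$ only through its residue field. The basic instance is
\begin{equation*}
\bC[GL_n(\bZ/p^r)]\cong\bC[GL_n(\bF_p[t]/t^r)].
\end{equation*}

\mbr

The conjecture was proved for $n=2$ in \cite{onn}, and for $GL_n$ with $r=2$ by
Singla \cite{singla}. The latter result was extended to reductive groups in very
good characteristic in \cite{sv}. Groups of type $A_2$ with $p>3$ were treated by
explicit computation in \cite{akov-a2,ops}. The closest earlier result is due to
Hadas \cite{hadas}. For a smooth affine group scheme $\GG$, he proved that
$\GG(W_r(k))$ and $\GG(k[t]/t^r)$ have isomorphic group algebras when the
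characteristic of the finite field $k$ exceeds a bound depending on $\GG$ \emph{and
on $r$}. For a given prime this reaches only finitely many levels, so it does not
determine the zeta function of $\GG(k[[t]])$.

\mbr

Our main result (Theorems \ref{t:main} and \ref{t:onn}) treats all levels at once.
It gives a bound $p_0$, depending only on $\GG$, such that for $p\geq p_0$ and
\emph{every} $r$ the group algebra of $\GG(\fo/\pi^r)$ depends only on $r$ and the
residue field. It also gives Onn's conjecture for all $\la_1,\dotsc,\la_n$ when
$p\geq p_0(n)$. The ring $\fo$ may have equal characteristic, or mixed
characteristic with arbitrary ramification. Two consequences concern the infinite
groups themselves. The degree formula of the orbit method holds for the first
congruence subgroup of $\GG(\fo)$ (Theorem \ref{t:orbit}). For semisimple $\GG$, the
zeta function of $\GG(\bF_q[[t]])$ is virtually rational (Corollary
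\ref{c:rational}). As far as we know, rationality in equal characteristic had been
established only in types $A_1$ and $A_2$.

\mbr

As in \cite{hadas}, we use a formula of Frobenius that expresses moments of the
degree distribution through the number of solutions of commutator equations. Each
such count can be transferred between rings, at the cost of excluding finitely many
primes. But the number of distinct degrees grows with $r$, and so does the number
of moments that one seems to need. The new idea is to attach to a character the
whole sequence $d_0,d_1,d_2,\dotsc$ of degrees of its constituents on the
congruence subgroups. Over an unramified ring, the orbit method shows that $\log
d_j$ is a convex function of $j\geq1$ with boundedly many slopes. A distribution on
such sequences is determined by its mixed moments of \emph{bounded} order, however
long the sequences are. Section \ref{s:abstract} proves this for abstract finite
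groups, Section \ref{s:unramified} checks the hypothesis over unramified rings, and
Section \ref{s:equal} carries out the transfer.

\mbr

Section \ref{s:growth} contains a second result, which is new already in
characteristic zero. The abscissa of convergence of the zeta function of
$SL_n(\bZ_p)$ is at least $1/15$ by Larsen and Lubotzky \cite{ll}. Aizenbud and Avni
\cite{aa} showed that it is less than $22$, and Budur \cite{budur} that it is less
than $2$. We prove that it is at most $1$, which is its value for $n=2$.

\mbr

We do not settle Onn's conjecture for the remaining primes, and our $p_0$ is not
explicit. For general $\GG$ some restriction on $p$ is necessary, since the
statement fails for $SL_2$ when $p=2$ \cite{hs}.


\section{Abstract comparison theorem}\label{s:abstract}

\subsection{The statement}
By a \emph{filtered group of length $r$} we mean a finite group $\Ga$ with a chain
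of normal subgroups
\[
\Ga=\Ga_0\supseteq\Ga_1\supseteq\dotsb\supseteq\Ga_r=\{1\}.
\]
Let $\chi\in\Irr(\Ga)$. By Clifford's theorem, the irreducible constituents of
$\chi|_{\Ga_j}$ have a common degree $d_j(\chi)$. Thus $d_0(\chi)=\chi(1)$ and
$d_r(\chi)=1$. We call $(d_0(\chi),\dotsc,d_r(\chi))$ the \emph{profile} of $\chi$,
and the numbers
\[
\rho_j(\chi)=d_j(\chi)/d_{j+1}(\chi),\qquad 0\leq j<r,
\]
its \emph{ratios}. For $j_1,\dotsc,j_g\in\{0,\dotsc,r\}$, let
$m_\Ga(j_1,\dotsc,j_g)$ be the probability that
\[
[x_1,y_1]\dotsm[x_g,y_g]=1,
\]
where the $x_i$ and $y_i$ are chosen uniformly and independently from $\Ga_{j_i}$.

\begin{thm}[Abstract comparison theorem]\label{t:abstract}
Let $\Ga$ and $\Ga'$ be filtered groups of the same order and the same length $r$,
and let $a\geq1$. Assume that
\begin{enumerate}[$($i$)$]
\item all ratios of all $\chi\in\Irr(\Ga)$ lie in a set $A$ of at most $a$ positive
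numbers, and $\rho_1(\chi)\geq\rho_2(\chi)\geq\dotsb\geq\rho_{r-1}(\chi)$ for every
$\chi\in\Irr(\Ga)$;
\item $m_\Ga(j_1,\dotsc,j_g)=m_{\Ga'}(j_1,\dotsc,j_g)$ for all $g\leq 2a^2$ and all
$j_1,\dotsc,j_g$.
\end{enumerate}
Then there is a bijection $\Irr(\Ga)\to\Irr(\Ga')$ that preserves profiles. In
particular, $\bC[\Ga]\cong\bC[\Ga']$.
\end{thm}

Two features of the statement matter below. Condition (i) is imposed on only one of
the two groups, and the bound on $g$ does not involve $r$.

\subsection{An auxiliary result}
Put $u(\chi)=(d_j(\chi)^{-2})_{0\leq j\leq r}\in\bR^{r+1}$. Let $\nu_\Ga$ be the
probability measure on $\bR^{r+1}$ obtained by placing the mass
$\chi(1)^2/\abs{\Ga}$ at $u(\chi)$ for each $\chi\in\Irr(\Ga)$. The following is a
variant of the formula of Frobenius.

\begin{lem}\label{l:frobenius}
We have $m_\Ga(j_1,\dotsc,j_g)=\int u_{j_1}\dotsm u_{j_g}\,d\nu_\Ga(u)$.
\end{lem}

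\begin{proof}
Put $z_j=\abs{\Ga_j}^{-2}\sum_{x,y\in\Ga_j}[x,y]\in\bC[\Ga]$. Consider an
irreducible representation of $\Ga_j$ with character $\theta$. By Schur's lemma,
the average of $yx^{-1}y^{-1}$ over $y$ acts on it by
$\overline{\theta(x)}/\theta(1)$. Multiplying by $x$ and averaging over $x$, we see
that $z_j$ acts by $\theta(1)^{-2}$. Hence $z_j$ acts by the scalar
$d_j(\chi)^{-2}$ in the representation of $\Ga$ with character $\chi$. Finally,
$m_\Ga(j_1,\dotsc,j_g)$ is the coefficient of $1$ in $z_{j_1}\dotsm z_{j_g}$, and
the coefficient of $1$ in any $z\in\bC[\Ga]$ is
$\abs{\Ga}^{-1}\sum_\chi\chi(1)\chi(z)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:abstract}}
Write $\nu=\nu_\Ga$ and $\nu'=\nu_{\Ga'}$. Both measures are supported on finite
sets of points $u$ with positive coordinates and $u_r=1$. Such a point is determined
by its ratios $\rho_j(u)=(u_{j+1}/u_j)^{1/2}$. By (ii) and Lemma \ref{l:frobenius},
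a polynomial of degree at most $2a^2$ has the same integral against $\nu$ and
$\nu'$. Consequently, \emph{if a real polynomial of degree at most $a^2$ vanishes on
the support of $\nu$, then it vanishes on the support of $\nu'$}, because its square
has integral zero.

\mbr

Call $u$ \emph{admissible} if its ratios lie in $A$ and
$\rho_1(u)\geq\dotsb\geq\rho_{r-1}(u)$. By (i), the support of $\nu$ consists of
admissible points. We claim that the same is true of $\nu'$. The polynomials
$\prod_{\al\in A}(u_{j+1}-\al^2u_j)$ vanish on the support of $\nu$. Hence all
ratios lie in $A$ on the support of $\nu'$ as well. For $\al\in A$ put
\[
E_{j,\al}(u)=\prod_{\beta\in A\setminus\{\al\}}(u_{j+1}-\beta^2u_j).
\]
At a point whose ratios lie in $A$, this is nonzero exactly when $\rho_j(u)=\al$.
If $1\leq j\leq r-2$ and $\al<\beta$, then $E_{j,\al}E_{j+1,\beta}$ vanishes on the
support of $\nu$ and has degree at most $2a-2\leq a^2$. So it vanishes on the
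support of $\nu'$, and the claim follows.

\mbr

Now fix an admissible point $w$. The sequence $\rho_1(w),\dotsc,\rho_{r-1}(w)$
consists of at most $a$ constant runs. Let $J$ consist of $0$ and the first and last
index of each run. By monotonicity, an admissible point that has the same ratios as
$w$ at the indices in $J$ is equal to $w$. Therefore
\[
E_w=\prod_{j\in J}E_{j,\rho_j(w)}
\]
is nonzero at $w$ and vanishes at every other admissible point. Its degree is at
most $(2a+1)(a-1)\leq 2a^2$. Integrating it gives $\nu(\{w\})=\nu'(\{w\})$. The
number of $\chi\in\Irr(\Ga)$ with $u(\chi)=w$ is $\abs{\Ga}\,w_0\,\nu(\{w\})$, and
likewise for $\Ga'$. Since $\abs{\Ga}=\abs{\Ga'}$, the theorem follows. \qed


\section{Application to groups over unramified rings}\label{s:unramified}

\subsection{Notation and terminology}
From now on, $\fo$ is a complete discrete valuation ring with finite residue field
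$k$ of order $q$ and characteristic $p$. We write $F$ for its fraction field, $v$
for the normalized valuation, $\pi$ for a uniformizer, and $\fo_r=\fo/\pi^r\fo$. We
fix a character $\psi$ of $F$ that is trivial on $\fo$ but not on $\pi^{-1}\fo$.
Characters of profinite groups are continuous, and $O_p(T)$ is the largest normal
$p$-subgroup of a finite group $T$.

\mbr

In this section $\fo=W(k)$ is the ring of Witt vectors, so that $\pi=p$. Let $\GG$
be a smooth closed subgroup scheme of $GL_N$ over $\fo$, defined by polynomials of
degree at most $\delta$ in the matrix entries. Its Lie algebra $\fg$ is a direct
summand of $M_N(\fo)$. Put $G=G_0=\GG(\fo)$, and let $G_j$ be the kernel of the
surjection $G\to\GG(\fo_j)$. We define $d_j(\chi)$ and $\rho_j(\chi)$ for
$\chi\in\Irr(G)$ by means of the subgroups $G_j$. For $j\geq1$ these notations also
make sense for $\chi\in\Irr(G_1)$. Our aim is to verify condition (i) of Theorem
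\ref{t:abstract}.

\begin{prop}\label{p:ratios}
There are constants $a$ and $p_1$, depending only on $N$ and $\delta$, with the
following property. If $p\geq p_1$, then the ratios $\rho_j(\chi)$, for all
$\chi\in\Irr(G)$ and all $j\geq0$, take at most $a$ values. Moreover,
$\rho_j(\chi)\geq\rho_{j+1}(\chi)$ for $j\geq1$.
\end{prop}

\subsection{The orbit method}\label{ss:orbit}
Assume that $p>4N$. We need the orbit method for the uniform groups
$G_j=\exp(p^j\fg)$, $j\geq1$, and for some slightly larger groups.

\begin{defin}
A subgroup $P$ with $G_1\subseteq P\subseteq G$ is \emph{linear} if
$P/G_1=\exp\fu$ for a $k$-subspace $\fu\subseteq M_N(k)$ consisting of nilpotent
matrices.
\end{defin}

Let $P$ be linear. Let $\fn\subseteq M_N(\fo)$ be the preimage of the nilpotent
algebra spanned by the matrices $x-1$ with $x\in P/G_1$. Then $\fn^N\subseteq
pM_N(\fo)$. Since $p>4N$, the series $\exp$ and $\log$ are mutually inverse
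bijections between $\fn$ and $1+\fn$, and they are compatible with reduction modulo
$p$. They match $\fn\cap\fg$ with $(1+\fn)\cap G$. It follows that $P$ is
torsion-free and that $\fp=\log P$ is the preimage of $\fu$ in $\fg$. In particular,
$\fp$ is an $\fo$-module. The lower central series of $P$ satisfies
\[
\gamma_{p-2}(P)\subseteq\gamma_{2N}(P)\subseteq G\cap(1+\fn^{2N})\subseteq
G_2\subseteq P^p .
\]

\mbr

We use the following form of the orbit method. Let $P$ be a finitely generated
torsion-free pro-$p$-group with $p\geq5$ and $\gamma_{p-2}(P)\subseteq P^p$, and let
$\fp$ be its Lazard Lie ring. Then the irreducible characters of $P$ are in
bijection with the $P$-orbits $\Om\subset\fp^*$ by the formula
\begin{equation}\label{e:kirillov}
\theta_\Om(\exp x)=\abs{\Om}^{-1/2}\sum_{\xi\in\Om}\xi(x).
\end{equation}
Moreover, for $\xi\in\Om$,
\begin{equation}\label{e:radical}
\theta_\Om(1)^2=\abs{\Om}=[\fp:\Rad\xi],\qquad
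\Rad\xi=\{x\in\fp\mid \xi([x,\fp])=1\}.
\end{equation}
For uniform groups see \cite{jz} and \cite[Theorem 2.6]{bs}. The general case is due
to Gonz\'alez-S\'anchez \cite{gs}.

\mbr

Let $P$ be linear or one of the $G_j$ with $j\geq1$. Every $\xi\in\fp^*$ has the
form $\psi\circ\om$ with $\om:\fg\to F$ an $\fo$-linear map. In a suitable basis of
$\fp$, the alternating form $\om([x,y])$ is the sum of a zero form and of hyperbolic
planes scaled by powers of $p$. Hence $\theta_\Om(1)$ is a power of $q$.

\begin{lem}\label{l:convex}
Let $\chi$ be an irreducible character of $G$ or of $G_1$. For $j\geq1$ we have
$\rho_j(\chi)\in\{1,q,\dotsc,q^{N^2}\}$ and $\rho_j(\chi)\geq\rho_{j+1}(\chi)$.
\end{lem}

\begin{proof}
Let $\theta_\Om$ be a constituent of $\chi|_{G_1}$, and let
$\xi=\psi\circ\om\in\Om$. By \eqref{e:kirillov}, the character of $G_j$ attached to
the orbit of $\xi|_{p^j\fg}$ is a constituent of $\theta_\Om|_{G_j}$. Write the form
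$\om([x,y])$ on $\fg$ as the sum of a zero form and of $h\leq N^2/2$ hyperbolic
planes scaled by $p^{-a_1},\dotsc,p^{-a_h}$. Applying \eqref{e:radical} to $G_j$, we
obtain
\[
\log_q d_j(\chi)=\sum_{i=1}^h\max(a_i-2j,\,0).
\]
Each summand is a convex function of $j$ whose successive differences lie in
$\{0,-1,-2\}$.
\end{proof}

\subsection{Auxiliary results on definable groups}\label{ss:definable}
It remains to control $\rho_0(\chi)$. This number depends on stabilizers in the
finite group $\GG(k)$. We will show that these stabilizers have bounded complexity,
however deep the level of $\chi$ is.

\mbr

Recall that the language of Denef and Pas has sorts for the valued field, the residue
field and the value group, connected by the valuation and an angular component map.
We use the following consequence of the quantifier elimination theorem of
\cite{pas}. Let $\Phi(x,y)$ be a formula with residue field variables $x$ and valued
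field variables $y$. Then there is a formula $\varphi(x,z)$ in the language of rings
such that, for all sufficiently large $p$, each set $\{x\mid\Phi(x,y)\}$ equals
$\{x\mid\varphi(x,c)\}$ for some tuple $c$ of elements of $k$.

\begin{lem}\label{l:definable}
For every formula $\varphi(x,z)$ in the language of rings, with $x$ an $N\times N$
matrix, there is a constant $C$ with the following property. Let $k$ be a finite
field of characteristic $p>C$, and suppose that $T=\{x\mid\varphi(x,c)\}$ is a
subgroup of $GL_N(k)$. Then
\begin{enumerate}[$($a$)$]
\item $O_p(T)=\exp\fu$ for a $k$-subspace $\fu$ of nilpotent matrices;
\item $L=T/O_p(T)$ has a normal subgroup $L^\circ$ of index at most $C$ that embeds
with index at most $C$ in $\MM(k)$, for some connected reductive $k$-group $\MM$ of
dimension at most $N^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Otherwise there are counterexamples $(k_i,T_i)$ for $C=i$, for every $i$. Let
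$(\kappa,T)$ be a nonprincipal ultraproduct of them. Then $\kappa$ is a pseudofinite
field of characteristic zero, and $T$ is a definable subgroup of $GL_N(\kappa)$. Let
$\HH$ be the identity component of the Zariski closure of $T$. The group
$T\cap\HH(\kappa)$ is normal of finite index in $T$. Being definable and Zariski
dense in $\HH$, it also has finite index in $\HH(\kappa)$, by the theory of dimension
and measure in pseudofinite fields \cite{cdm,hp}. Let $C$ bound both indices. Choose
a Levi decomposition $\HH=\UU\rtimes\MM$, with $\UU=\exp\fu$ the unipotent radical.
Note that $T$ normalizes $\HH$ and $\UU$.

These algebraic groups spread out over a finitely generated subring of $\kappa$. So
for almost all $i$ we obtain connected $k_i$-groups $\HH_i=\UU_i\rtimes\MM_i$ with
$\UU_i=\exp\fu_i$ and $\MM_i$ reductive. By \L o\'s's theorem, $T_i$ normalizes
$\HH_i(k_i)$ and $\UU_i(k_i)$, and $T_i\cap\HH_i(k_i)$ has index at most $C$ in both
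$T_i$ and $\HH_i(k_i)$. Fix such an $i>\max(C,N)$ and drop it from the notation.

A subgroup of index less than $p$ contains all elements of $p$-power order. Hence
$\UU(k)\subseteq O_p(T)\subseteq\HH(k)$, and the image $L^\circ$ of $T\cap\HH(k)$ in
$\MM(k)$ contains the subgroup $\MM(k)^+$ generated by the $p$-elements. The image
of $O_p(T)$ is then a normal $p$-subgroup of $\MM(k)^+$. It is trivial, because it
lies in the unipotent radicals of two opposite Borel subgroups. Thus
$O_p(T)=\UU(k)$, and (a) and (b) hold. This is a contradiction.
\end{proof}

\begin{lem}\label{l:reductive}
In the situation of Lemma $\ref{l:definable}$, assume also that $p\geq5$.
\begin{enumerate}[$($a$)$]
\item The group $H^2(L,\bC^\times)$ has order prime to $p$.
\item For fixed $k$, the numbers $\tau(1)/\abs{L}$ with $\tau\in\Irr(L)$ lie in a
set that is independent of $T$ and whose size is bounded in terms of $N$ and $C$.
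\end{enumerate}
\end{lem}

\begin{proof}
(a) The group $\MM(k)^+\subseteq L^\circ$ has index prime to $p$ in $L$. So
restriction to it is injective on the $p$-part of $H^2$. It is the quotient of
$\MM_{\rm sc}(k)$ by a central subgroup of order prime to $p$, where $\MM_{\rm sc}$
is the simply connected cover of the derived group of $\MM$. For $p\geq5$, the group
$\MM_{\rm sc}(k)$ is perfect and has trivial Schur multiplier \cite{steinberg}.

(b) Since $\MM(k)/\MM(k)^+$ is abelian, $L^\circ$ is normal in $\MM(k)$, as well as
in $L$. Choose a constituent of $\tau|_{L^\circ}$, and choose
$\sigma\in\Irr(\MM(k))$ lying over it. Then $\tau(1)/\abs{L}$ and
$\sigma(1)/\abs{\MM(k)}$ differ by a fraction whose numerator and denominator are at
most $C^2$. The number of isomorphism classes of connected reductive $k$-groups of
dimension at most $N^2$ is bounded independently of $k$. By Lusztig's classification,
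so is the number of character degrees of each $\MM(k)$; see \cite[Chapter 2]{gm}.
\end{proof}

\subsection{Proof of Proposition \ref{p:ratios}}
By Lemma \ref{l:convex}, it suffices to bound the number of values of
$\rho_0(\chi)=\chi(1)/d_1(\chi)$. We apply Clifford theory repeatedly, in the manner
of \cite{avni,akov-base}.

\mbr

Put $T_0=G$, $\chi_0=\chi$ and $P_1=G_1$. Suppose that we are given a linear
subgroup $P_i$ that is normal in $T_{i-1}$, and a character
$\chi_{i-1}\in\Irr(T_{i-1})$ that induces $\chi$. Choose a constituent $\theta_i$ of
$\chi_{i-1}|_{P_i}$. Let $T_i$ be its stabilizer in $T_{i-1}$, and let
$\chi_i\in\Irr(T_i)$ be the character over $\theta_i$ that induces $\chi_{i-1}$. Let
$P_{i+1}\supseteq P_i$ be the preimage of $O_p(T_i/G_1)$.

We claim that $P_{i+1}$ is linear if $p$ is large in terms of $N$, $\delta$ and $i$.
Let $\psi\circ\om_i$ be a point of the orbit that corresponds to $\theta_i$, and put
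$\fp_i=\log P_i$. By \eqref{e:kirillov},
\[
T_i=\bigl\{g\in T_{i-1}\;\big\vert\;\exists\,h\in P_i\ \ \forall\,x\in\fp_i:\
\om_i(gxg^{-1}-hxh^{-1})\in\fo\bigr\}.
\]
Both $P_i$ and $\fp_i$ are described by the equations of $\GG$ and a spanning set of
the subspace $\fu_i$ with $P_i/G_1=\exp\fu_i$. Only the truncated exponential over
$k$ is needed for this. So, by induction, $T_i/G_1\subseteq GL_N(k)$ is defined by a
Denef--Pas formula that depends only on $N$, $\delta$ and $i$. Its parameters are the
coefficients of the equations of $\GG$, of the $\om_l$, and of lifts of spanning sets
of the $\fu_l$, for $l\leq i$. By \S\ref{ss:definable}, Lemma \ref{l:definable}
applies to $T_i/G_1$ with a constant $C$ depending only on $N$, $\delta$ and $i$.
Part (a) of that lemma proves the claim.

\mbr

The subspaces $\fu_i$ increase, so $P_{i+1}=P_i$ for some $i\leq N^2$. Thus only
boundedly many formulas and conditions on $p$ have been used. For this $i$ write
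$T=T_i$, $P=P_i$, $\theta=\theta_i$ and $L=T/P$. Then $L$ is a group as in Lemma
\ref{l:definable}(b).

The character $\theta$ is invariant under $T$. For each prime $\ell\neq p$, it
extends to the preimage of a Sylow $\ell$-subgroup of $L$, because $P$ is a
pro-$p$-group \cite[Corollary 8.16]{isaacs}. Hence the obstruction in
$H^2(L,\bC^\times)$ to extending $\theta$ to $T$ has $p$-power order. It vanishes by
Lemma \ref{l:reductive}(a). By Gallagher's theorem \cite[Corollary 6.17]{isaacs}, we
get $\chi_i(1)=\theta(1)\tau(1)$ for some $\tau\in\Irr(L)$. Therefore
\[
\rho_0(\chi)=\frac{[G:T]\,\theta(1)\,\tau(1)}{d_1(\chi)}
=\abs{\GG(k)}\cdot\frac{\theta(1)}{d_1(\chi)\,[P:G_1]}\cdot\frac{\tau(1)}{\abs{L}}.
\]
The numbers $\theta(1)$, $d_1(\chi)$ and $[P:G_1]$ are powers of $q$. The
constituents of $\theta|_{G_1}$ have degree $d_1(\chi)$, so the middle factor lies
between $q^{-N^2}$ and $1$. The last factor takes boundedly many values by Lemma
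\ref{l:reductive}(b). \qed


\section{An equal characteristic analogue of the orbit method}\label{s:equal}

\subsection{The setup}
We now allow $\fo$ to be any complete discrete valuation ring with finite residue
field. Let $\GG$ be a smooth affine group scheme of finite type over $\bZ[1/M]$,
where $M\geq1$. We regard $\GG(\fo_r)$ as a filtered group by means of the kernels
of its reduction maps. The main results of the paper are the following two theorems.

\begin{thm}\label{t:main}
There is a constant $p_0$, depending only on $\GG$, with the following property. If
$\fo$ and $\fo'$ have the same finite residue field of characteristic $p\geq p_0$,
then for every $r\geq1$ there is a bijection
$\Irr(\GG(\fo_r))\to\Irr(\GG(\fo'_r))$ that preserves profiles. In particular,
\[
\bC[\GG(\fo_r)]\cong\bC[\GG(\fo'_r)]\qquad\text{for all }r\geq1.
\]
\end{thm}

For a sequence $\la=(\la_1,\dotsc,\la_n)$ of positive integers, put
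$G_\la(\fo)=\Aut_\fo\bigl(\bigoplus_i\fo_{\la_i}\bigr)$.

\begin{thm}[Onn's conjecture for large primes]\label{t:onn}
For every $n$ there is a constant $p_0(n)$ with the following property. If $\fo$ and
$\fo'$ have the same finite residue field of characteristic $p\geq p_0(n)$, then
$\bC[G_\la(\fo)]\cong\bC[G_\la(\fo')]$ for all $\la=(\la_1,\dotsc,\la_n)$.
\end{thm}

\subsection{The transfer principle}\label{ss:transfer}
We need only the simplest case of the transfer principle. It follows from Pas's cell
decomposition \cite{pas}; see \cite[\S9]{cl}. Let $\Phi(x,z)$ be a Denef--Pas formula
without parameters, with valued field variables $x=(x_1,\dotsc,x_m)$ and value group
variables $z=(z_1,\dotsc,z_l)$. Then there is a constant $p_\Phi$ such that, for
$p\geq p_\Phi$ and \emph{all} $z\in\bZ^l$, the Haar measure of
\[
\{x\in\fo^m\mid\Phi(x,z)\}
\]
depends only on $z$ and the residue field of $\fo$. Here $\fo^m$ has measure $1$.

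\subsection{Proof of Theorem \ref{t:main}}\label{ss:proof-main}
After enlarging $M$, we may embed $\GG$ as a closed subgroup scheme of $GL_N$. Let
$\delta$ bound the degrees of its equations, and let $a$ and $p_1$ be as in
Proposition \ref{p:ratios}. It suffices to compare $\Ga=\GG(W(k)/p^r)$ with
$\Ga'=\GG(\fo_r)$, where $\fo$ is any ring with residue field $k$. By smoothness,
these groups have the same order. For $p\geq p_1$, Proposition \ref{p:ratios} shows
that $\Ga$ satisfies condition (i) of Theorem \ref{t:abstract}.

To verify condition (ii), consider the open subgroups
\[
K_j=\{x\in GL_N(\fo)\mid x\bmod\pi^r\in\GG(\fo_r),\ \ x\equiv1\bmod\pi^j\},
\qquad 0\leq j\leq r.
\]
We have $K_j/K_r=\Ga'_j$. The additive Haar measure $\mu$ of $M_N(\fo)$ restricts to
a Haar measure on $GL_N(\fo)$. Hence
\begin{equation}\label{e:volume}
m_{\Ga'}(j_1,\dotsc,j_g)=
\frac{\mu^{2g}\bigl\{(x_i,y_i)\in\prod_iK_{j_i}\times K_{j_i}\;\big\vert\;
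\prod_i[x_i,y_i]\in K_r\bigr\}}{\prod_i\mu(K_{j_i})^2}.
\end{equation}
For fixed $g$, the sets in \eqref{e:volume} are defined by fixed formulas, in which
$r,j_1,\dotsc,j_g$ are value group variables. Only the values $g\leq2a^2$ are needed.
So \S\ref{ss:transfer} gives one bound on $p$ beyond which (ii) holds for all $r$.
Theorem \ref{t:abstract} completes the proof. \qed

\subsection{Proof of Theorem \ref{t:onn}}
Consider the order
\[
\La=\{x\in M_n(\fo)\mid v(x_{ab})\geq\la_a-\la_b\ \text{ for all }a,b\}
\]
and its ideal $I=\{x\mid v(x_{ab})\geq\la_a\text{ for all }a,b\}$. The endomorphism
ring of $\bigoplus_i\fo_{\la_i}$ is $\La/I$. Since $1+I\subseteq\La^\times$, we have
$G_\la(\fo)=\La^\times/(1+I)$. Its order depends only on $\la$ and $q$. We filter
this group by the images of $K_0=\La^\times$ and of $K_j=1+\pi^j\La$ for $1\leq j\leq
r=\max_i\la_i$.

The unit group scheme of $\La$ is smooth, and its congruence subgroups are the $K_j$.
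The left regular representation identifies it with the centralizer of the right
multiplications in $GL(\La)\cong GL_{n^2}$. It is therefore defined by linear
equations. For $\fo=W(k)$, Proposition \ref{p:ratios} applies with $N=n^2$ and
$\delta=1$. It gives condition (i) of Theorem \ref{t:abstract}, with constants that
do not depend on $\la$.

Formula \eqref{e:volume} holds with the condition $\prod_i[x_i,y_i]\in1+I$ in the
numerator. The sets in it are defined by fixed formulas, with $\la_1,\dotsc,\la_n$
among the value group variables. We conclude as in \S\ref{ss:proof-main}. \qed

\subsection{Coadjoint orbits and rationality}
Let $\GG$ be as in Theorem \ref{t:main}. Let $G_j$ be the $j$-th congruence subgroup
of $\GG(\fo)$, and let $\fg$ be the Lie algebra of $\GG$ over $\fo$.

\begin{thm}\label{t:orbit}
Suppose that $p$ is large in terms of $\GG$. Then for every $\fo$ with residue
characteristic $p$ and every $r\geq1$, there is a bijection
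$\Om\mapsto\chi_\Om$ from the set of $G_1$-orbits in $(\pi\fg/\pi^r\fg)^*$ to
$\Irr(G_1/G_r)$ such that $\chi_\Om(1)=\abs{\Om}^{1/2}$.
\end{thm}

\begin{proof}
For $\fo=W(k)$ this is \eqref{e:kirillov}. We show that the number of characters of
each degree, and the number of orbits of each size, depend only on $k$ and $r$.

Filter $\Ga=G_1/G_r$ by the subgroups $G_{j+1}/G_r$. For $\fo=W(k)$, condition (i) of
Theorem \ref{t:abstract} holds by Lemma \ref{l:convex}. Condition (ii) follows from
\eqref{e:volume} as before. This proves the assertion about characters.

For the orbits, let $X_b$ be the set of $\xi\in(\pi\fg/\pi^r\fg)^*$ with
$[\pi\fg:\Rad\xi]=q^b$. These sets partition $(\pi\fg/\pi^r\fg)^*$, because $\Rad\xi$
is an $\fo$-submodule. Write $\xi=\psi\circ\om$ with $\om:\fg\to\pi^{-r}\fo$ an
$\fo$-linear map. Membership in $X_b$ is a condition on the elementary divisors of
the form $\om([x,y])$, and so it is definable. The condition that an element of $\Ga$
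fixes $\xi$ is also definable. Hence, for $e=0,1,2$, the sum
$\sum_{\xi\in X_b}\abs{\Stab_\Ga(\xi)}^e$ is a fixed power of $q^r$ and $q$ times the
measure of a definable set, with $r$ and $b$ as value group variables. (To put this
set in $\fo^m$, rescale $\om$ by an element of valuation $r$ and integrate over that
element.) By \S\ref{ss:transfer}, these sums do not depend on $\fo$. Neither does
\[
\sum_{\xi\in X_b}\bigl(\abs{\Stab_\Ga(\xi)}-q^{-b}\abs{\Ga}\bigr)^2 .
\]
This sum vanishes for $\fo=W(k)$ by \eqref{e:radical}, and so it vanishes for every
$\fo$. Thus $X_b$ consists of exactly $q^{-b}\abs{X_b}$ orbits, each of size $q^b$.
\end{proof}

\begin{cor}\label{c:rational}
Assume that the Lie algebra of $\GG_\bQ$ is perfect, for instance that $\GG_\bQ$ is
semisimple. If $p$ is large in terms of $\GG$, then for every $\fo$ with residue
field $k$ of characteristic $p$ we have
\[
\zeta_{\GG(\fo)}(s)=\zeta_{\GG(W(k))}(s).
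\]
In particular, $\zeta_{\GG(k[[t]])}(s)$ is virtually rational, has a rational
abscissa of convergence, and extends meromorphically to $\bC$.
\end{cor}

\begin{proof}
The number of irreducible characters of $\GG(\fo)$ of a given degree is the supremum
over $r$ of the corresponding numbers for $\GG(\fo_r)$. So the equality follows from
Theorem \ref{t:main}. The remaining assertions hold for $\GG(W(k))$ by \cite[Theorem
1.1]{jz}.
\end{proof}

\subsection{Concluding remarks}
The bijections above are not canonical, and they cannot in general preserve character
values. For $\GG=GL_1$ and odd $p$, the group $(\bZ/p^3)^\times$ has characters of
order $p^2$, while $(\bF_p[t]/t^3)^\times$ has none. So $\bC$ cannot be replaced by
$\bQ$ in Theorem \ref{t:main}. Similarly, the group $1+t\bF_p[[t]]$ has characters of
order $p^2$, while its Lie algebra has exponent $p$. So formula \eqref{e:kirillov}
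itself is false in equal characteristic, even though the degrees that it predicts are
correct.


\section{A uniform bound for representation growth}\label{s:growth}

\subsection{The statement}
\begin{thm}\label{t:growth}
Let $n\geq2$. Suppose either that $\fo$ has characteristic zero, with $p$ arbitrary,
or that $p$ is large in terms of $n$. Then $\zeta_{SL_n(\fo)}(s)$ converges for
$\operatorname{Re}s>1$. Equivalently, for every $\epsilon>0$ the group $SL_n(\fo)$
has $O(D^{1+\epsilon})$ irreducible representations of dimension at most $D$.
\end{thm}

For $SL_2(\bZ_p)$ the abscissa of convergence equals $1$ \cite{jz,hs}, so no smaller
bound holds for all $n$. The proof follows the reductions modulo $\pi$ of the
centralizers of a matrix. These are closely related to the \emph{shadows} of
\cite{akov-a2}.

\subsection{Auxiliary results}
For a unital subalgebra $C\subseteq M_n(k)$, put
\[
c(C)=n^2-\dim C,\qquad b(C)=\dim C/[C,C].
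\]

\begin{lem}\label{l:subalgebra}
We have $2(b(C)-1)\leq c(C)+1$.
\end{lem}

\begin{proof}
We may assume that $k$ is algebraically closed. The unital subalgebras $C'$ with
$\dim C'=\dim C$ and $b(C')\geq b(C)$ form a closed subset of a Grassmannian. By
Borel's fixed point theorem, we may therefore assume that $C$ is normalized by the
diagonal torus. Then $C$ is spanned by some of the matrix units $E_{ij}$ with $i\neq
j$, together with the diagonal idempotents of the blocks of a partition of
$\{1,\dotsc,n\}$.

If both $E_{ij}$ and $E_{ji}$ lie in $C$, then $\{i\}$ and $\{j\}$ are blocks, and we
merge them. This yields a partition into $h$ \emph{parts}. Each part either supports
a full matrix algebra of size at least $2$, or is one of the original blocks, in
which case we call it \emph{scalar}. Let $m_1,m_2,\dotsc$ be the sizes of the scalar
parts.

The diagonal matrices contribute at most $h$ to $b(C)$, since
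$E_{ii}-E_{jj}=[E_{ij},E_{ji}]$. If $E_{ij}\in C$ and $i,j$ lie in different blocks,
then $E_{ij}$ is its own commutator with an idempotent of $C$. On a scalar part, the
relation $E_{ij}\in C$ is a strict partial order, and $E_{ij}\in[C,C]$ unless $(i,j)$
is a covering pair. The covering pairs form a graph without triangles. By Mantel's
theorem,
\[
b(C)\leq h+\sum_l\lfloor m_l^2/4\rfloor .
\]
On the other hand, if $i\neq j$ do not lie in a common part of matrix type, then at
most one of $E_{ij}$ and $E_{ji}$ belongs to $C$. Counting also the missing diagonal
matrices, we get
\[
c(C)\geq\binom h2+\sum_l\Bigl(\binom{m_l}2+m_l-1\Bigr).
\]
It remains to note that $2(h-1)\leq\binom h2+1$ and $2\lfloor
m^2/4\rfloor\leq\binom m2+m-1$ for all positive integers $h$ and $m$.
\end{proof}

For $X\in M_n(\fo_j)$, let $Z(X)\subseteq M_n(\fo_j)$ be its centralizer, and let
$C(X)\subseteq M_n(k)$ be the image of $Z(X)$. Write $X_i=X\bmod\pi^i$ for $i\leq j$.
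The algebras $C(X_i)$ decrease with $i$. The kernel of $Z(X)\to C(X)$ is isomorphic
to $Z(X_{j-1})$. Hence
\begin{equation}\label{e:index}
\log_q[M_n(\fo_j):Z(X)]=\sum_{i=1}^j c(C(X_i)).
\end{equation}
The left side is even, because $Z(X)$ is the radical of the alternating form
$\tr(X[Y,Y'])$. Since this holds for every $j$, each $c(C(X_i))$ is even.

\begin{lem}\label{l:lifts}
Let $X\in M_n(\fo_j)$ and $C=C(X)$. Modulo scalars, the number of lifts $X'\in
M_n(\fo_{j+1})$ of $X$ with $C(X')=C$ is at most $q^{3c(C)/2}$.
\end{lem}

\begin{proof}
Let $X'$ and $X'+\pi^jB$ be two such lifts, with $B\in M_n(k)$. Given $y,y'\in C$,
lift them to $Y\in Z(X')$ and $Y'\in Z(X'+\pi^jB)$. Then $\tr(X'[Y,Y'])=0$ and
$\tr((X'+\pi^jB)[Y,Y'])=0$, so that $\tr(B[y,y'])=0$. Thus $B$ lies in
$[C,C]^\perp$. This space has dimension $c(C)+b(C)$ and contains the scalars. Since
$c(C)$ is even, Lemma \ref{l:subalgebra} gives $b(C)-1\leq c(C)/2$.
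\end{proof}

\subsection{Proof of Theorem \ref{t:growth}}
By Corollary \ref{c:rational}, we may assume that $\fo$ has characteristic zero. Let
$s>1$ be real. Passing to an open subgroup does not change the abscissa of
convergence \cite{ll}. So we may replace $SL_n(\fo)$ by a small uniform subgroup
$\exp\fh$, where $\fh=p^e\fsl_n(\fo)$. By the orbit method, in the form
\cite[Corollary 2.13]{jz} that includes $p=2$, its zeta function is
\[
\sum_{\xi\in\fh^*}[\fh:\Rad\xi]^{-(s+2)/2}.
\]
The trace form identifies $\fh^*$ with $\fsl_n(F)/\fh^\vee$, where $\fh^\vee$ is the
dual lattice. If $\xi$ corresponds to $Y$, then $[\fh:\Rad\xi]$ is the order of the
image of $\ad Y:\fh\to\fsl_n(F)/\fh^\vee$. Replacing these lattices by commensurable
ones changes each term, and the whole sum, by bounded factors only. Identifying
$\fsl_n(F)$ with $M_n(F)/F$, we are thus reduced to proving that $\sum_{m\geq1}S_m$
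converges, where
\[
S_m=\sum_X[M_n(\fo_m):Z(X)]^{-(s+2)/2}.
\]
Here $X$ runs over the classes modulo scalars of matrices in $M_n(\fo_m)$ whose
reduction modulo $\pi$ is not scalar.

\mbr

The numbers $c_j=c(C(X_j))$ are even and satisfy $2\leq c_1\leq\dotsb\leq c_m<n^2$.
There are at most $(m+1)^{n^2}$ such sequences. Fix one of them, and choose
$X_1,X_2,\dotsc,X_m$ successively. By \eqref{e:index}, the $j$-th choice carries the
weight $q^{-c_j(s+2)/2}$. If $j>1$ and $c_j=c_{j-1}$, then $C(X_j)=C(X_{j-1})$. By
Lemma \ref{l:lifts}, this step contributes a factor of at most
\[
q^{3c_j/2}\cdot q^{-c_j(s+2)/2}=q^{-c_j(s-1)/2}\leq q^{-(s-1)}.
\]
There are at most $n^2$ other steps, and each contributes a factor of at most
$q^{n^2}$. Therefore
\[
S_m\leq(m+1)^{n^2}\,q^{n^4}\,q^{-(s-1)(m-n^2)},
\]
and the series converges. \qed


\end{document}
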